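\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\ba}{\bar a}
\newcommand{\hP}{\widehat{P}}
\newcommand{\bw}{\boldsymbol{\omega}}

\begin{document}
\title{Stationary distributions and long time limits of the stochastic vertex models}
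\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all long time limits of the stochastic higher spin six vertex (SHS6V) model on $\Z$, for arbitrary initial data. When the spin parameters $I,J$ are integers, the limits are exactly the mixtures of product measures and blocking measures. This classifies the stationary distributions in every moving frame of rational speed: blocking measures occur at speed $J/I$ and at no other speed. In the two standard regimes with non-integer spin, one of which contains the $q$-Hahn Boson process, only mixtures of product measures occur. These results answer two questions of Lin. The proof combines the Yang--Baxter equation with an estimate of Mermin--Wagner type, which shows that every limit is governed by a stationary distribution of a continuous time particle system.
\end{abstract}
\maketitle

\section{Introduction}
A conservative particle system on $\Z$ typically has one translation invariant extremal stationary distribution for each density. The hard part of a classification is to decide which other stationary distributions exist. Liggett \cite{Lig76} did this for the asymmetric simple exclusion process (ASEP). Lin \cite{Lin23} did it for the stochastic six vertex (S6V) model in the frames of speed $0$ and $1$, and for the SHS6V model with integer spins at speed $0$. He left open the SHS6V model in a moving frame, as well as the case of non-integer spins. We treat both problems by solving a more general one: we describe every distribution that can be seen after a long time, whatever the initial data.

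\subsection{The models}\label{sec:models}
We use the parameters $q,\alpha,I,J$ of \cite{CP16} and put $\nu=q^{-I}$. The state space is $\GG=\{0,\dots,I\}^{\Z}$ if $I$ is a positive integer, and $\GG=\Z_{\ge0}^{\Z}$ otherwise.

Consider a vertex that receives $m$ lines from below and $j\in\{0,1\}$ lines from the left. It sends $j'\in\{0,1\}$ lines to the right and $m+j-j'$ lines upward, where
\begin{equation}\label{eq:weights}
p(m):=\PP(j'=1\mid j=0)=\frac{\alpha(1-q^m)}{1+\alpha},\qquad
r(m):=\PP(j'=0\mid j=1)=\frac{1-\nu q^m}{1+\alpha}.
\end{equation}
Updating a row of such vertices from left to right defines a Markov operator $T_\alpha$ on $\GG$; see Section \ref{sec:rows} for infinite configurations. Operators act on measures from the right, so products are read from left to right. For $J\in\Z_{\ge1}$, fusion \cite[Section 3]{CP16} identifies one step of the SHS6V model with
\begin{equation}\label{eq:S}
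S=T_\alpha T_{\alpha q}\cdots T_{\alpha q^{J-1}}.
\end{equation}
The case $I=J=1$ is the S6V model \cite{GS92,BCG16}, with $b_1=1-p(1)$, $b_2=1-r(0)$ and $q=b_1/b_2$.

When $J$ is not an integer, the update is built from the $q$-Hahn distribution \cite{Pov13}. Write $(z;q)_m=\prod_{i=0}^{m-1}(1-zq^i)$. For $q\in(0,1)$, $u\in[0,1)$ and $v\le u$, this distribution is
\begin{equation}\label{eq:phi}
\varphi_{u,v}(j\mid m)=\frac{(q;q)_m}{(q;q)_j(q;q)_{m-j}}\,\frac{(u;q)_{m-j}}{(v;q)_m}\prod_{i=0}^{j-1}(u-vq^i),\qquad 0\le j\le m.
\end{equation}
Let $P_u$ be the parallel update in which a site with $m$ particles sends $j\sim\varphi_{u,\nu}(\cdot\mid m)$ of them to its right neighbor. Let $Q_v$ be the left to right update in which a site sends $j\sim\varphi_{\nu,v}(\cdot\mid m)$ particles, where now $m$ includes the particles it has just received. Then $Q_vP_u$ is the SHS6V update continued to $(\alpha,\alpha q^J)=(-v,-u)$; see Remark \ref{rmk:cont}.

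\begin{defin}\label{def:regimes}
The SHS6V model $(g_t)_{t\ge0}$ is the Markov process on $\GG$ with transition operator $S$, in one of the following regimes.
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item $I,J\in\Z_{\ge1}$ and $S$ is given by \eqref{eq:S}. Either $0<q<1$ and $\alpha<-q^{-I-J+1}$, or $q>1$ and $-q^{-I-J+1}<\alpha<0$. We also include the S6V model with $b_1=b_2\in(0,1)$, for which $I=J=q=1$.
\item $J\in\Z_{\ge1}$, $0<q<1$, $0\le\nu<1$, $\alpha>0$, and $S$ is given by \eqref{eq:S}.
\item $0<q<1$, $0\le\nu<u<1$, $v\le\nu$, and $S=Q_vP_u$. For $v=\nu$ this is the $q$-Hahn Boson process.
\end{enumerate}
\end{defin}

\subsection{Main results}
Let $W(m)=|(\nu;q)_m/(q;q)_m|$, with $W\equiv1$ if $q=1$. Define the probability distributions
\[
\pi_\lambda(m)\propto\lambda^mW(m),\qquad \mu_\lambda:=\pi_\lambda^{\otimes\Z},\qquad\lambda\in\Lambda.
\]
Here $\Lambda=[0,\infty]$ and $\pi_\infty=\delta_I$ in (R1), while $\Lambda=[0,1)$ in (R2) and (R3). The $\mu_\lambda$ are the product $q$-negative binomial measures.

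In (R1) with $q\ne1$, put $\mu^*_\lambda:=\bigotimes_{x\in\Z}\pi_{\lambda q^{-Ix}}$ for $0<\lambda<\infty$. If $q>1$, then $\mu_\lambda^*$-almost surely both sums in
\[
\n(g):=\sum_{x\ge1}g(x)-\sum_{x\le0}\big(I-g(x)\big)
\]
are finite. If $q<1$, we define $\n(g)$ by the same formula with $g$ replaced by $I-g$. The \emph{blocking measures} are $\mu_{(n)}:=\mu_\lambda^*(\,\cdot\mid\n=n)$, $n\in\Z$. They do not depend on $\lambda$, because two configurations with the same value of $\n$ differ by moving finitely many particles.

Let $\tau_kg(x)=g(x+k)$. For $k\in\Z$ and $\ell\in\Z_{\ge1}$, let $\II^{k,\ell}$ be the set of stationary distributions of $(\tau_{kt}g_{\ell t})_{t\ge0}$. This process is the model in the frame of speed $k/\ell$, observed every $\ell$ steps. Let $\II_e^{k,\ell}$ be the set of extreme points of $\II^{k,\ell}$.

\begin{theorem}\label{thm:stat}
In (R1) with $q\neq1$ and $k/\ell=J/I$, we have
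\[
\II^{k,\ell}_e=\{\mu_\lambda\}_{\lambda\in\Lambda}\cup\{\mu_{(n)}\}_{n\in\Z}.
\]
In all other cases of (R1)--(R3), we have $\II^{k,\ell}_e=\{\mu_\lambda\}_{\lambda\in\Lambda}$. In every case, each element of $\II^{k,\ell}$ is a unique mixture of elements of $\II_e^{k,\ell}$.
\end{theorem}

\begin{remark}
Theorems 1.3, 1.5 and 1.10 of \cite{Lin23} are the cases of (R1) in which $(k,\ell)=(0,1)$, or $(k,\ell)=(1,1)$ and $I=J=1$. For $I=J\ge2$ and $(k,\ell)=(1,1)$, \cite[Theorem 1.11]{Lin23} shows that the listed measures are stationary, and \cite[Remark 1.12]{Lin23} asks whether the list is complete. Theorem \ref{thm:stat} says that it is. Regimes (R2) and (R3) address \cite[Remark 1.13]{Lin23}. Note that (R3) contains non-integer values $I=J$, namely $v=u\nu$, and that no blocking measure exists there.
\end{remark}

Theorem \ref{thm:stat} follows from a statement that assumes no stationarity. Let $\LL$ be the set of probability measures on $\GG$ that can be written as a weak limit
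\[
\lim_{i\to\infty}\sigma_iS^{t_i},\qquad t_i\to\infty,
\]
with arbitrary initial distributions $\sigma_i$. Since $\sigma_i$ may be translated, the observer may follow any path in space-time. Let $\EE=\{\mu_\lambda\}_{\lambda\in\Lambda}\cup\{\mu_{(n)}\}_{n\in\Z}$ in (R1) with $q\ne1$, and $\EE=\{\mu_\lambda\}_{\lambda\in\Lambda}$ otherwise.

\begin{theorem}\label{thm:limit}
In each of (R1)--(R3), $\LL$ is the set of mixtures of elements of $\EE$.
\end{theorem}

In (R1) the state space is compact, which gives the following consequence.

\begin{cor}
In (R1), for any metric inducing weak convergence, the distance from $\sigma S^t$ to the set of mixtures of elements of $\EE$ tends to $0$ as $t\to\infty$, uniformly in $\sigma$.
\end{cor}

\begin{remark}
Theorem \ref{thm:limit} does not say which mixture a given initial distribution selects. We also do not treat $q\le0$, or integer $I$ together with non-integer $J$.
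\end{remark}

\subsection{The proof idea}
The argument of \cite{Lin23} couples a stationary distribution with its shift. It shows that if the two are different, then the densities at $-\infty$ and $+\infty$ differ by at least one. For $I=1$ this forces them to be $0$ and $1$. For $I\ge2$ it leaves room for shocks between intermediate densities. In (R2) with $\nu>0$ there is a further obstacle: $1-r(m)$ decreases in $m$, so the vertex rule is not attractive.

We argue differently. The operators $T_\alpha$ commute, so it is enough to understand a long run of identical rows. Give each row its own parameter, and let $F$ be the expectation of a local function $f$ of the current through a fixed bond near time $n$. By the Yang--Baxter equation, $F$ has the same derivative $\Delta$ with respect to the parameter of each earlier row. Moreover, $\Delta$ is a multiple of the expectation of $\A f$, where $\A$ is the generator of ASEP acting on the current \emph{as a sequence indexed by time}.

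On the other hand, the row at distance $s$ in the past affects $F$ through only $O(s)$ vertices. Bessel's inequality then gives $\Delta^2\sum_{s\le n}1/s\le C$, so $\Delta\to0$. In the limit, the current is therefore stationary for ASEP, and Liggett's theorem identifies its law. The current in turn determines the law of the configuration.

In (R3) we perturb parameters attached to diagonals instead of rows. This shows that every limit is stationary for a continuous time zero range process, whose stationary distributions we classify directly.

\subsection{Related literature}
Product stationary measures for these models appear in \cite{Pov13,Agg18,IMS20}. Aggarwal \cite{Agg20} classified the translation invariant stationary distributions of the S6V model, and proved convergence of local statistics at continuity points of the limit shape. For the $q$-Hahn Boson process, the translation invariant classification was posed in \cite[Section 3.1]{Cor15}; see \cite{FGS16} for related mass migration processes. Intermediate shocks are a known obstacle when a site can hold several particles; they are left open for multilane exclusion in \cite{ABBS}. For the KPZ equation, stationary shocks were excluded in \cite{DS24} by computing their fluctuations.

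Mountford \cite{Mou95} and Ram\'irez and Varadhan \cite{RV96} proved that every limit point of a continuous time, finite range spin system on $\Z$ is stationary. This fails in discrete time \cite{CM11}. Our estimate is modeled on their use of a slow time change, with a change of the spectral parameter in its place. It is also close to the logarithmic variance bound of \cite{NP95}. The differentiated Yang--Baxter equation goes back to Sutherland \cite{Sut70}. Markov operators that exchange parameters were studied in \cite{Pet21,PS22}, and the diagonal parameters of the $q$-Hahn model in \cite{Kor22}. Counting sign changes of discrepancies, as in Section \ref{sec:zrp}, is an idea from \cite{Lig76}; see also \cite{And82,MP95}.

\subsection*{Outline}
Section \ref{sec:pre} collects preliminaries. Section \ref{sec:current} proves the estimate on the current. Theorem \ref{thm:limit} is proved for (R1) and (R2) in Section \ref{sec:classify}, and for (R3) in Section \ref{sec:qhahn}. Section \ref{sec:frames} deduces Theorem \ref{thm:stat}.

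\subsection*{Notations}
A \emph{local} function is bounded and depends on finitely many coordinates. $\Ber[z]$ is the Bernoulli distribution with odds $z\in[0,\infty]$, that is, with mean $z/(1+z)$. The positive constants $c,C,M$ may depend on the model and on the local function at hand, but never on the initial data.

\section{Some preliminaries}\label{sec:pre}
In Sections \ref{sec:pre}--\ref{sec:classify} we assume (R1) or (R2). We write $T$ for any one of the factors in \eqref{eq:S}, and $\alpha$ for its parameter.

\subsection{Rows of vertices}\label{sec:rows}
Put
\[
a=\frac{(1-q)\alpha}{1+\alpha},\qquad \ba=a+q-1,\qquad [m]=\frac{1-q^m}{1-q},\qquad w(m)=\frac{\nu q^m-1}{1-q}.
\]
If $q=1$, put $a=\ba=1-b_1$, $[m]=m$ and $w(m)=1-m$. In all cases $a>0$, $\ba\ne0$, and
\begin{equation}\label{eq:pr}
p(m)=a[m],\qquad r(m)=\ba\,w(m),\qquad [m+1]=q[m]+1,\qquad w(m+1)=qw(m)-1.
\end{equation}
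Since $1-p(m)-r(m)=q^m(1-r(0))$, the conditions in (R1) and (R2) give
\begin{equation}\label{eq:nondeg}
p(m)\le1-c,\qquad r(m)\le1-c,\qquad c\le p(m)+r(m)\le1
\end{equation}
for every allowed $m$. In (R1), $p$ is strictly increasing and $r$ is strictly decreasing.

Let $(\eta_t)$ be the process with transition operator $T$. The vertex $(x,t)$ has inputs $m=\eta_t(x)$ from below and $K_x(t)\in\{0,1\}$ from the left. We call $K_x=(K_x(t))_t$ the \emph{current} into column $x$. Given independent uniform variables $U(x,t)$ on $[0,1]$, the update is
\begin{equation}\label{eq:update}
K_{x+1}(t)=\begin{cases}1,&U(x,t)<p(m),\\0,&U(x,t)\ge1-r(m),\\K_x(t),&\text{otherwise,}\end{cases}
\qquad \eta_{t+1}(x)=m+K_x(t)-K_{x+1}(t).
\end{equation}
In the first two cases we say that the vertex \emph{resets}. Given $\eta_t$, the vertices of row $t$ reset independently, each with probability at least $c$. Hence $K_x(t)$ is determined by the nearest resetting vertex to the left of $x$, and \eqref{eq:update} defines the process on all of $\GG$.

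\begin{lemma}\label{lem:speed}
Take two copies that agree on $(y,\infty)$ at some time and obey \eqref{eq:update} with the same $U$ in all columns $x>y$. Their currents into column $y+1$ may be arbitrary, provided that they are independent of the variables $U$ in these columns. For $d\ge Ms$, the probability that the copies differ in a column $x>y+d$ during the next $s$ rows is at most $Ce^{-cd}$.
\end{lemma}
\begin{proof}
Suppose that the copies agree on $(Y,\infty)$ at the start of a row. The first resetting vertex to the right of $Y$ is the same in both, and the copies agree beyond it. Thus in $s$ rows the boundary $Y$ advances by at most a sum of $s$ independent geometric variables. Apply the Chernoff bound.
\end{proof}

In particular, $T$ maps local functions to uniform limits of local functions, so it is weakly continuous on measures. Also, local statistics are limits of those obtained by emptying all sites to the left of $-N$ at time $0$.

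\subsection{ASEP and the Yang--Baxter equation}
For $t\in\Z$, let $\A_t$ be the generator on $\{0,1\}^\Z$ that changes the pair of coordinates $(t,t+1)$ from $(0,1)$ to $(1,0)$ at rate $1$, and from $(1,0)$ to $(0,1)$ at rate $q$. Then $\A=\sum_t\A_t$ is the generator of ASEP. For $q>1$ put
\[
\n'(K):=\sum_{t<0}K(t)-\sum_{t\ge0}\big(1-K(t)\big),
\]
and for $q<1$ replace $K$ by $1-K$ in this formula. Let $\beta_n$ be the measure $\bigotimes_t\Ber[\lambda q^t]$ conditioned on $\n'=n$. It does not depend on $\lambda$.

\begin{theorem}[Liggett \cite{Lig76}; see also {\cite[Chapter VIII]{Lig85}}]\label{thm:liggett}
Let $\gamma$ be a probability measure on $\{0,1\}^\Z$ with $\int\A f\,d\gamma=0$ for every local $f$. Then $\gamma$ is a mixture of the measures $\Ber[z]^{\otimes\Z}$, $z\in[0,\infty]$, and, if $q\neq1$, the measures $\beta_n$, $n\in\Z$.
\end{theorem}

Place a vertex with parameter $a'$ on top of a vertex with parameter $a$. Let $\mathsf M_{a,a'}$ be the kernel from the inputs $(m;j_0,j_1)$ of this pair to its outputs, where $j_0$ belongs to the lower vertex. The Yang--Baxter equation \cite[Proposition 2.5]{Bor17}, \cite[Appendix C]{CP16} reads
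\begin{equation}\label{eq:ybe}
\mathsf R_{a,a'}\mathsf M_{a',a}=\mathsf M_{a,a'}\mathsf R_{a,a'},\qquad
\mathsf R_{a,a'}:=1+\frac{a-a'}{aa'+qa-a'}\,\A_0,
\end{equation}
where $\mathsf R_{a,a'}$ acts on $(j_0,j_1)$. This normalization can be checked entry by entry from \eqref{eq:pr}, also for $q=1$. For example, if $\chi$ denotes the coefficient of $\A_0$, the entry from $(0,0)$ to $(0,1)$ is
\[
(1-a'[m])\,a[m]=(1-\chi)(1-a[m])\,a'[m]+q\chi\,a[m]\,(1-a'[m-1]).
\]

Apply \eqref{eq:ybe} successively in the columns $-N,\dots,x-1$ of two consecutive rows $t,t+1$ that receive no lines from the left. Since $\mathsf R_{a,a'}$ fixes the input $(0,0)$, we obtain the following.

\begin{lemma}\label{lem:swap}
Exchanging the parameters $(a,a')$ of these two rows has the same effect on the joint law of their outputs as applying $\mathsf R_{a,a'}$ to $(K_x(t),K_x(t+1))$. In particular, the factors in \eqref{eq:S} commute.
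\end{lemma}

For the last claim, sum over $K_x(t),K_x(t+1)$ and let $N\to\infty$. If the denominator in \eqref{eq:ybe} vanishes, use continuity in $a$ before taking this limit.

\subsection{Eternal solutions}
An \emph{eternal solution} is a process $(\eta,K,U)$ indexed by $\Z^2$, with $\eta_t\in\GG$, that obeys \eqref{eq:update} at every vertex. We require that for every $t$, the variables $U$ in rows $s\ge t$ are independent and uniform given $(\eta_s)_{s\le t}$ and the variables $U$ in earlier rows. For every $n$, the sequence $(K_x(t))_{t\ge-n}$ is a function of $\eta_{-n}$ and of $U(y,t)$ with $y<x$, $t\ge-n$. Letting $n\to\infty$ shows that
\begin{equation}\label{eq:indep}
K_x\text{ is independent of }\big(U(y,t)\big)_{y\ge x,\ t\in\Z}.
\end{equation}

Part (i) of the next lemma is known \cite{Agg18,IMS20}. Part (ii) is a higher spin version of the construction in \cite[Section 6]{Lin23}.

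\begin{lemma}\label{lem:explicit}
\begin{enumerate}[label=(\roman*),leftmargin=2em]
\item For $\lambda\in\Lambda$ there is an eternal solution with $\eta_t\sim\mu_\lambda$ and $K_x\sim\Ber[\lambda a/|\ba|]^{\otimes\Z}$ for all $x,t$.
\item In (R1) with $q\ne1$, for $0<\lambda<\infty$ there is an eternal solution with $\eta_t\sim\mu^*_{\lambda q^t}$ and $K_x\sim\bigotimes_t\Ber[\lambda q^{t-Ix}]$. It satisfies, almost surely,
\begin{equation}\label{eq:charge}
\n(\eta_t)=\n'(K_x)+t+I(x-1).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
A vertex only mixes the two states $(m+1,0)$ and $(m,1)$, and $W(m+1)[m+1]=W(m)|w(m)|$. It follows that the vertex is reversible with respect to $\pi_\lambda\otimes\Ber[\lambda a/|\ba|]$.

In (R1) we have $w\ge0$. Give the two states the weights $\lambda^{m+1}W(m+1)$ and $\lambda^{m+1}W(m)$. The vertex multiplies these weights by
\[
1-a[m+1]+\ba[m+1]=q^{m+1}\qquad\text{and}\qquad 1+aw(m)-\ba w(m)=\nu q^m,
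\]
respectively. Hence it maps $\pi_\lambda\otimes\Ber[\lambda]$ to $\pi_{q\lambda}\otimes\Ber[\nu\lambda]$.

Now feed the quadrant $[-N,\infty)^2$ with independent inputs having the asserted marginals. By the two local identities, the edges crossing any down-right path are independent and have the asserted marginals. The resulting laws are consistent in $N$ and define the eternal solutions.

To prove \eqref{eq:charge}, let $q>1$. As $N\to\infty$, the probability that a line crosses the bottom or the right side of the box $[x,N]\times[-N,t-1]$ tends to $0$. Conservation of lines gives $\sum_{s<t}K_x(s)=\sum_{y\ge x}\eta_t(y)$. Conservation of holes in the opposite quadrant gives $\sum_{s\ge t}(1-K_x(s))=\sum_{y<x}(I-\eta_t(y))$. Subtracting the two identities yields \eqref{eq:charge}. For $q<1$, exchange lines and holes.
\end{proof}

Conditioning the solution in (ii) on $\n(\eta_0)$ shows that $\mu_{(n)}T=\mu_{(n+1)}$. We also have $\n(\tau_kg)=\n(g)-Ik$. Therefore
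\begin{equation}\label{eq:action}
\mu_\lambda S=\mu_\lambda,\qquad\mu_{(n)}S=\mu_{(n+J)},\qquad\mu_{(n)}\circ\tau_k^{-1}=\mu_{(n-Ik)}.
\end{equation}

\section{Current analysis}\label{sec:current}
In this section we show that the current becomes stationary for ASEP.

\begin{prop}\label{prop:key}
Let $f$ be a local function on $\{0,1\}^\Z$. For all large $n$, all $x\in\Z$ and every distribution of $\eta_0$,
\[
\big|\E\big[(\A f)\big(K_x(n+\cdot)\big)\big]\big|\le\frac{C}{\sqrt{\log n}}.
\]
\end{prop}

We need an elementary lemma, which will be used again in Section \ref{sec:qhahn}.

\begin{lemma}\label{lem:bessel}
Let $\xi$ be a random variable with $|\xi|\le1$, and let $(\Sigma_z)$ be pairwise orthogonal random variables bounded by $C$. For $1\le s_0\le s\le s_1$, let $Z_s$ be disjoint sets of indices with $|Z_s|\le Cs$. Suppose that a number $\Delta$ satisfies
\[
\Big|\Delta-\sum_{z\in Z_s}\E[\xi\Sigma_z]\Big|\le Ce^{-cs},\qquad s_0\le s\le s_1.
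\]
Then $\Delta^2\sum_{s=s_0}^{s_1}1/s$ is bounded by a constant that depends only on $c$ and $C$.
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, $\Delta^2/s\le2C\sum_{z\in Z_s}\E[\xi\Sigma_z]^2+2C^2e^{-2cs}$. Sum over $s$ and use Bessel's inequality $\sum_z\E[\xi\Sigma_z]^2\le C^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We may assume that $x=0$, that $|f|\le1$, and that $f$ depends on the coordinates $0,\dots,k$. By Lemma \ref{lem:speed}, we may also assume that $\eta_0$ is deterministic and vanishes to the left of $-N$, as long as our constants do not depend on $N$. Only the vertices in $[-N,-1]\times[0,n+k+1]$ are then relevant.

Give row $t$ its own parameter $a_t$, and set
\[
\xi=f\big(K_0(n+\cdot)\big),\qquad F(a_0,\dots,a_{n+k+1})=\E[\xi].
\]
This is a polynomial. Let $\partial_tF$ be its derivative in $a_t$ at the point $(a,\dots,a)$.

Apply Lemma \ref{lem:swap} to rows $t,t+1$ with parameters $(a+\varepsilon,a)$. Since $\mathsf R_{a+\varepsilon,a}=1+\varepsilon(a\ba)^{-1}\A_0+O(\varepsilon^2)$, the terms of order $\varepsilon$ give
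\begin{equation}\label{eq:suth}
\partial_{t+1}F-\partial_tF=\frac1{a\ba}\,\E\big[(\A_{t-n}f)\big(K_0(n+\cdot)\big)\big],\qquad0\le t\le n+k.
\end{equation}
We have $\partial_{n+k+1}F=0$, and $\A_jf=0$ unless $-1\le j\le k$. Summing \eqref{eq:suth}, we find that
\begin{equation}\label{eq:Delta}
\partial_tF=\Delta:=-\frac1{a\ba}\,\E\big[(\A f)\big(K_0(n+\cdot)\big)\big]\qquad\text{for every }0\le t<n.
\end{equation}

Let $\Sigma_{y,t}$ be the logarithmic derivative in $a$ of the weight of the configuration realized at the vertex $(y,t)$. By \eqref{eq:pr} and \eqref{eq:nondeg}, $|\Sigma_{y,t}|\le C$. Reveal the vertices row by row, from left to right. The weights at each vertex sum to one, so the $\Sigma_{y,t}$ are martingale differences. In particular they are orthogonal. Differentiating the product of the weights gives
\[
\partial_tF=\sum_{y=-N}^{-1}\E[\xi\Sigma_{y,t}].
\]
Since $\Sigma_{y,t}$ has conditional mean zero, $|\E[\xi\Sigma_{y,t}]|$ is at most $C$ times the largest change in the conditional expectation of $\xi$ caused by switching the outputs of $(y,t)$. Put $s=n+k+1-t$. By Lemma \ref{lem:speed}, this change is at most $Ce^{-c|y|}$ when $|y|>Ms$. Hence
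\[
\Big|\Delta-\sum_{|y|\le Ms}\E[\xi\Sigma_{y,t}]\Big|\le Ce^{-cs},\qquad k+2\le s\le n+k+1.
\]
Lemma \ref{lem:bessel} now gives $\Delta^2\log n\le C$.
\end{proof}

\section{From currents to configurations and proof of Theorem \ref{thm:limit} in (R1) and (R2)}\label{sec:classify}

Any eternal solution may be regarded as starting at time $-n$, for arbitrarily large $n$. Proposition \ref{prop:key} and Theorem \ref{thm:liggett} therefore give the following.

\begin{cor}\label{cor:current}
In every eternal solution, the law of each $K_x$ is a mixture of the measures $\Ber[z]^{\otimes\Z}$ and, if $q\ne1$, the measures $\beta_n$.
\end{cor}

We next show that a column is determined by the current entering it and by its own variables $U$, as in Loynes' construction of a stationary queue \cite{Loy62}. Fix an eternal solution and a column $x$. Let $(m^{n,j}_t)_{t\ge-n}$ be the vertical state obtained by running \eqref{eq:update} in this column from the value $j$ at time $-n$, with the given $K_x$ and $U(x,\cdot)$.

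\begin{lemma}\label{lem:loynes}
Almost surely, $\eta_t(x)=\lim_{n\to\infty}m_t^{n,0}$ for all $t$. In (R2), moreover, $K_x$ has law $\Ber[\alpha\lambda]^{\otimes\Z}$ conditionally on a random $\lambda\in[0,1)$ that does not depend on $x$.
\end{lemma}
\begin{proof}
If $K_x(t)=0$, the state moves by $0$ or $-1$, and if $K_x(t)=1$, it moves by $0$ or $+1$. Thus two trajectories cannot cross, and they stay together after meeting. So $m^{n,0}_t$ is nondecreasing in $n$ and is at most $\eta_t(x)$. It suffices to show that $\PP(m_t^{n,0}=\eta_t(x))\to1$.

In (R1), both $p$ and $1-r$ are strictly increasing. Whatever the value of $K_x(t)$, a positive gap between two trajectories never grows, and it shrinks with probability at least $c$. Hence $m^{n,0}$ and $m^{n,I}$ merge before time $t$ with probability tending to one. The trajectory $\eta_\cdot(x)$ lies between them.

In (R2), $r$ is bounded below, so $\PP(K_x(t)=0\mid\text{earlier rows})\ge c$. Thus $K_x$ has infinitely many zeros at negative times. Since $q<1$, this excludes the measures $\beta_n$ from Corollary \ref{cor:current}. Therefore each $K_x$ has a random density $\zeta_x$, the same in both time directions, and its entries are i.i.d.\ given $\zeta_x$. By \eqref{eq:update},
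\[
\eta_t(x)/t\to\zeta_x-\zeta_{x+1}\qquad\text{as }t\to+\infty\text{ and as }t\to-\infty.
\]
Since $\eta_t(x)\ge0$, the limit is zero. Hence $\zeta_x=\zeta$ does not depend on $x$, and there are deterministic integers $j_n=o(n)$ with $\PP(\eta_{-n}(x)\le j_n)\to1$.

Condition on $\zeta$, and define $\lambda$ by $\alpha\lambda=\zeta/(1-\zeta)$. By \eqref{eq:indep}, $m^{n,j}$ is a birth and death chain that steps up with probability $\zeta r(m)$ and down with probability $(1-\zeta)p(m)$. For $0<\zeta<1$ its reversible measure is $\lambda^mW(m)$, and $W$ is bounded away from $0$ and $\infty$. If $\lambda\in[1,\infty]$, the chain is not positive recurrent, so $m_0^{n,0}\to\infty$ in probability. This contradicts $m_0^{n,0}\le\eta_0(x)<\infty$. Hence $\lambda<1$ almost surely.

The mean time needed to pass from $m$ to $m-1$ equals
\[
\frac{1}{(1-\zeta)p(m)W(m)}\sum_{i\ge0}\lambda^iW(m+i),
\]
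which is bounded in $m\ge1$. Since $j_n=o(n)$, the chain $m^{n,j_n}$ hits $0$ before time $t$ with probability tending to one. At that moment, all trajectories started from $[0,j_n]$ have merged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit} in (R1) and (R2)]
By \eqref{eq:action}, for every $t$, a mixture of elements of $\EE$ is the image of another such mixture under $S^t$. So it belongs to $\LL$.

Conversely, let $\sigma\in\LL$. The factors of $S$ commute, so we may apply all copies of one factor $T$ last. Thus $\sigma=\lim_i\sigma_i'T^{t_i}$ for some probability measures $\sigma_i'$. For each $k$ the sequence $\sigma_i'T^{t_i-k}$ is tight, because $\eta_{t-k}(x)\le\eta_t(x)+k$. Along a diagonal subsequence we obtain limits $\sigma^{(k)}$ with $\sigma^{(0)}=\sigma$ and $\sigma^{(k+1)}T=\sigma^{(k)}$. Kolmogorov's extension theorem gives an eternal solution with $\eta_0\sim\sigma$.

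Lemma \ref{lem:loynes} expresses $\eta_\cdot(x)$, and hence $K_{x+1}$, as a measurable function of $K_x$ and $U(x,\cdot)$. This function is the same for all eternal solutions. Iterating over the columns and using \eqref{eq:indep}, we obtain a Markov kernel $\Psi_x$ such that, in every eternal solution,
\[
\text{law of }\eta_0|_{[x,\infty)}=(\text{law of }K_x)\,\Psi_x.
\]
We identify $\Psi_x$ from Lemma \ref{lem:explicit}. By part (i), it maps $\Ber[\lambda a/|\ba|]^{\otimes\Z}$ to the restriction of $\mu_\lambda$ to $[x,\infty)$. Condition the solution in part (ii) on the event $\n'(K_x)=n$, which depends only on $K_x$. By \eqref{eq:charge}, $\Psi_x$ maps $\beta_n$ to the restriction of $\mu_{(n+I(x-1))}$.

In (R2) we have $a/|\ba|=\alpha$. By Lemma \ref{lem:loynes}, $\sigma$ agrees on $[x,\infty)$ with a mixture of the $\mu_\lambda$ that does not depend on $x$. So $\sigma$ equals this mixture.

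In (R1), Corollary \ref{cor:current} shows that for each $x$, $\sigma$ agrees on $[x,\infty)$ with some mixture of elements of $\EE$. Hence $\sigma$ is a weak limit of such mixtures. By the last identity in \eqref{eq:action}, $\mu_{(n)}$ converges to $\mu_0$ or $\mu_\infty$ as $n\to\pm\infty$. Thus $\EE$ is compact, and its mixtures form a closed set.
\end{proof}

\section{The $q$-Hahn update and proof of Theorem \ref{thm:limit} in (R3)}\label{sec:qhahn}
Throughout this section we assume (R3) and write $P=P_u$, $Q=Q_v$.

\subsection{Properties of the $q$-Hahn distribution}
Put $h_{y,y'}(m)=\prod_{i=0}^{m-1}(y'-yq^i)/(q;q)_m$. By the $q$-binomial theorem its generating function is $(yz;q)_\infty/(y'z;q)_\infty$. Hence
\begin{equation}\label{eq:conv}
h_{y,y'}*h_{y',y''}=h_{y,y''},\qquad
\varphi_{y'/y'',\,y/y''}(j\mid m)=\frac{h_{y,y'}(j)\,h_{y',y''}(m-j)}{h_{y,y''}(m)}.
\end{equation}
We think of disjoint intervals $(y,y']$ as carrying independent integer masses with weights $\lambda^mh_{y,y'}(m)$. The second formula is then the conditional law of the mass of $(y,y']$, given the mass of $(y,y'']$.

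The $q$-analogue of P\'olya's urn couples the laws $\varphi_{y',y}(\cdot\mid m)$ for all $m$. Build a random set $H\subseteq\Z_{\ge1}$ as follows. If $H$ contains $j$ of the first $m$ integers, include $m+1$ with probability $(y'q^{m-j}-yq^m)/(1-yq^m)$. By induction and the $q$-Pascal rule,
\begin{equation}\label{eq:urn}
|H\cap[1,m]|\sim\varphi_{y',y}(\cdot\mid m),\qquad\PP(H=\emptyset)=\frac{(y';q)_\infty}{(y;q)_\infty}>0.
\end{equation}
We realize all updates by independent sets $H$. In the update $Q$, a site with $H=\emptyset$ sends nothing. So $Q$ is well defined on $\GG$, and it maps local functions to uniform limits of local functions.

The measure $\pi_\lambda$ is the law of the mass of $(\nu,1]$. Under $P$, each site passes on the mass of $(\nu,u]$. Under $Q$, each site receives and then passes on the mass of $(v,\nu]$, if we start far to the left with an input of that law. Thus \eqref{eq:conv} gives $\mu_\lambda P=\mu_\lambda Q=\mu_\lambda$.

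\begin{remark}\label{rmk:cont}
We explain the link with the SHS6V weights, which is not needed in the proofs. For $u=\nu q^J$, the matrix $P_u$ is the SHS6V update with $\alpha=-\nu$; see \cite[Proposition 6.7]{Bor17} and \cite[Section 5]{CP16}. On finite configurations, \eqref{eq:conv} gives $Q_v=P_v^{-1}$, where $P_v$ is defined by continuation in the parameter. By \eqref{eq:S}, $Q_vP_u$ is therefore the SHS6V update with $(\alpha,\alpha q^J)=(-v,-u)$ whenever $v=\nu q^i$ and $u=\nu q^{i+J}$ with $i,J\in\Z_{\ge1}$. The entries of both matrices are rational in the parameters, so they agree in general.
\end{remark}

\subsection{Exchanging two diagonals}
For $\bw=(\omega_d)_{d\in\Z}$ with $\omega_d<u$, let $\hP_{\bw}$ be the parallel update in which site $d$ \emph{keeps} $j\sim\varphi_{u,\omega_d}(\cdot\mid g(d))$ particles and sends the others to $d-1$. If $\omega_d=\nu$ for all $d$, we write $\hP$. This is $P$ followed by $\tau_1$. Let $X_d^{b',b}$ be the operator that moves $j\sim\varphi_{b',b}(\cdot\mid g(d))$ particles from $d$ to $d+1$.

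The next lemma is a Yang--Baxter relation of the kind found in \cite{Pet21,Kor22}. We give a direct proof, based on the identity \cite[Proposition 1.2]{Cor15}
\begin{equation}\label{eq:sym}
\sum_{j=0}^m\varphi_{y',y}(j\mid m)\,q^{jk}=\sum_{j=0}^k\varphi_{y',y}(j\mid k)\,q^{jm},\qquad0\le y\le y'<1.
\end{equation}

\begin{lemma}\label{lem:exchange}
Let $\omega_d=b\le\omega_{d+1}=b'$ with $0\le b'<u$, and let $\bw'$ be $\bw$ with these two entries exchanged. Then $X_d^{b',b}\,\hP_{\bw'}=\hP_{\bw}\,X_d^{b',b}$.
\end{lemma}
\begin{proof}
Both sides are rational in $b,b'$, so we may assume $0<b<b'$. On both sides, site $d$ starts with the interval $(b,1]$ and sends the mass of $(u,1]$ to $d-1$. By \eqref{eq:conv} we may perform this step first. The particles sent from $d+2$ to $d+1$ may be added last.

It remains to compare two kernels on pairs $(m_1,m_2)$ with a fixed sum $N$, where $m_1$ is the mass left at $d$ and $m_2$ is the mass at $d+1$. Let $\mathsf U_{y',y}$ move $j\sim\varphi_{y',y}(\cdot\mid m_1)$ particles from the first coordinate to the second. Let $\mathsf V_y$ replace $m_2$ by $j\sim\varphi_{u,y}(\cdot\mid m_2)$. We must show that
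\begin{equation}\label{eq:UV}
\mathsf U_{b'/u,\,b/u}\,\mathsf V_b=\mathsf V_{b'}\,\mathsf U_{b',b}.
\end{equation}

Put $e=bb'/u$, and condition the interval $(e,1]$ to have mass $N$. For a cut point $y\in(e,1)$, let $m_1$ and $m_2$ be the masses of $(y,1]$ and $(e,y]$, and let $\varrho_y$ be the law of $m_2$. Let $\mathsf C_{y\to y'}$ be the conditional law of the masses for the cut $y'$, given those for the cut $y$. By \eqref{eq:conv}, the two sides of \eqref{eq:UV} are
\[
\mathsf C_{b/u\to b'/u}\,\mathsf C_{b'/u\to b'}\qquad\text{and}\qquad\mathsf C_{b/u\to b}\,\mathsf C_{b\to b'}.
\]
By \eqref{eq:sym}, $\mathsf C_{y\to y'}$ maps $q^{km_2}$ to a polynomial in $q^{m_2}$ of degree at most $k$. The coefficient of $q^{km_2}$ is $\varphi_{y',y}(0\mid k)$ if $y'>y$, and $\varphi_{y'/y,\,e/y}(k\mid k)$ if $y'<y$.

The adjoint of $\mathsf C_{y\to y'}:L^2(\varrho_{y'})\to L^2(\varrho_y)$ is $\mathsf C_{y'\to y}$, which also does not raise degrees. Hence $\mathsf C_{y\to y'}$ maps the $k$-th monic orthogonal polynomial of $\varrho_{y'}$, in the variable $q^{m_2}$, to that of $\varrho_y$ times the coefficient above. These polynomials form a basis for $0\le k\le N$. So \eqref{eq:UV} follows from
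\[
\varphi_{b'/u,\,b/u}(0\mid k)\,\varphi_{u,b}(k\mid k)=\frac{u^k(b'/u;q)_k}{(b;q)_k}=\varphi_{u,b'}(k\mid k)\,\varphi_{b',b}(0\mid k).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:commute}
The operators $P$ and $Q$ commute.
\end{cor}
\begin{proof}
Let $\bw^d$ equal $v$ at $d$ and $\nu$ elsewhere, and put $Q^{(N)}=X_{-N}^{\nu,v}\cdots X_{N-1}^{\nu,v}$. Lemma \ref{lem:exchange} gives $Q^{(N)}\hP_{\bw^N}=\hP_{\bw^{-N}}Q^{(N)}$. For local $f$, we have $Q^{(N)}f\to Qf$ uniformly, by \eqref{eq:urn}. Letting $N\to\infty$ gives $Q\hP=\hP Q$. Finally, $Q$ commutes with shifts.
\end{proof}

\subsection{A continuous time zero range process}\label{sec:zrp}
Let $\B_d$ be the derivative of $X_d^{b',\nu}$ in $b'$ at $b'=\nu$, and put $\B=\sum_d\B_d$. By \eqref{eq:phi}, $\B$ generates the process in which a site with $m$ particles sends $j$ of them to the right at rate
\[
\frac{\nu^{j-1}}{1-q^j}\,\frac{W(m-j)}{W(m)},\qquad1\le j\le m.
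\]
This is a totally asymmetric case of the process in \cite{BC16}. Take the law of $H$ in \eqref{eq:urn} with parameters $(\nu+\varepsilon,\nu)$, restrict it to nonempty sets, divide by $\varepsilon$, and let $\varepsilon\to0$. The limit is a finite measure, which gives mass $q^m/(1-\nu q^m)$ to the event $\min H=m+1$. Let $\Gamma$ be its total mass. The process can thus be run with independent rate $\Gamma$ Poisson clocks at the sites, carrying i.i.d.\ marks $H$. At a ring, a site with $m$ particles sends $|H\cap[1,m]|$ of them.

Let $\phi(m)$ be the mean number of particles sent per unit time by such a site. The description by marks shows that $\phi$ is strictly increasing, and the formula for the rates shows that it is bounded.

\begin{prop}\label{prop:keyB}
For local $f$ and all large $n$, we have $\sup_{g\in\GG}|\hP^n\B f(g)|\le C/\sqrt{\log n}$.
\end{prop}
\begin{proof}
Assume that $|f|\le1$ and that $f$ depends on the sites $-k,\dots,0$. Put $F(\bw)=\hP^n_{\bw}f(g)$, and let $\partial_dF$ be its derivative in $\omega_d$ at $\bw\equiv\nu$. Lemma \ref{lem:exchange} gives $X_d^{b',\nu}\hP_{\bw'}^n=\hP^n_{\bw}X_d^{b',\nu}$. Differentiating in $b'$, we get
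\[
\B_d\hP^nf(g)+\partial_dF=\partial_{d+1}F+\hP^n\B_df(g).
\]
Under $\hP_{\bw}$ particles only move to the left, so $\partial_dF=0$ for $d<-k$. Put $\Delta=-\hP^n\B f(g)$. Summing over $d$ gives
\begin{equation}\label{eq:DeltaB}
\partial_sF=\Delta+\sum_{d=-k-1}^{s-1}\B_d\hP^nf(g),\qquad s\ge1.
\end{equation}

Run two copies of $\hP$ that agree on $(s,\infty)$, using the same sets $H$. The rightmost site where they differ never moves to the right. It moves to the left whenever its own set $H$ is empty, which has a fixed positive probability. Hence, for $t\ge Ms$, the copies differ on $[-k,\infty)$ after $t$ steps with probability at most $Ce^{-ct}$. In particular, the sum in \eqref{eq:DeltaB} is at most $Cse^{-cn}$ in absolute value for $s\le n/M$.

Let $\xi$ be the value of $f$ after $n$ steps. Let $\Sigma_{s,t}$ be the logarithmic derivative in $\omega_s$ of the probability of the choice made by site $s$ at time $t$. If this site keeps $j$ of its $m$ particles, then
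\[
\Sigma_{s,t}=\sum_{i=0}^{m-1}\frac{q^i}{1-\nu q^i}-\sum_{i=0}^{j-1}\frac{q^i}{u-\nu q^i},
\]
which is bounded uniformly in $j$ and $m$. As in Section \ref{sec:current}, these variables are orthogonal and $\partial_sF=\sum_{t=0}^{n-1}\E[\xi\Sigma_{s,t}]$. By the coupling above, the terms with $n-1-t\ge Ms$ contribute at most $Ce^{-cs}$ in total. So Lemma \ref{lem:bessel} applies for $1\le s\le n/M$, and it gives $\Delta^2\log n\le C$.
\end{proof}

\begin{prop}\label{prop:zrp}
Let $\sigma$ be a probability measure on $\GG$ with $\int\B f\,d\sigma=0$ for every local $f$. Then $\sigma$ is a mixture of the measures $\mu_\lambda$, $\lambda\in[0,1)$.
\end{prop}
\begin{proof}
The rates are bounded, have finite range, and extend continuously to $(\Z_{\ge0}\cup\{\infty\})^\Z$. So $\sigma$ is stationary for the process generated by $\B$ \cite[Section I.3]{Lig85}. The same holds for $\mu_\lambda$, by Proposition \ref{prop:keyB} and $\mu_\lambda\hP=\mu_\lambda$. By ergodic decomposition we may assume that $\sigma$ is ergodic in time.

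By stationarity, the mean current $\bar\phi=\int\phi(g(x))\,d\sigma$ does not depend on $x$, and $\bar\phi<\sup\phi$. The function $\lambda\mapsto\int\phi\,d\pi_\lambda$ is continuous, vanishes at $0$, and tends to $\sup\phi$ as $\lambda\uparrow1$. Choose $\lambda<1$ at which it equals $\bar\phi$.

Under $\sigma$, the time average of the current through each bond converges to $\bar\phi$ in $L^1$. This is also true under $\mu_\lambda$. Indeed, the limit exists by the ergodic theorem and is the same for all bonds. It is therefore a shift invariant function of the i.i.d.\ initial data and clocks, and hence constant.

Run two copies $g,g'$ with the same clocks and marks. A limit point of the Ces\`aro averages started from $\sigma\otimes\mu_\lambda$ gives a stationary coupling with marginals $\sigma$ and $\mu_\lambda$, which we run for all real times. Site $x$ carries $|g(x)-g'(x)|$ \emph{discrepancies}, whose sign is that of $g(x)-g'(x)$. At a ring, a batch of them may move to $x+1$, where they cancel in pairs with discrepancies of the opposite sign. Discrepancies leave $x$ at the mean rate
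\[
D_x=\E\big|\phi(g(x))-\phi(g'(x))\big|\le\sup\phi.
\]
Let $\kappa_x$ be the mean rate at which pairs cancel at $x$. A stationary process with integrable increments has increments of mean zero, so $D_{x-1}-D_x=2\kappa_x$. Hence $\sum_x\kappa_x<\infty$.

Let $\theta_x$ be the mean rate at which a nonempty batch leaves $x$ with sign opposite to that of the previous batch. In any time interval, the signs leaving $x$ form a subsequence of the signs initially present followed by the signs arriving. Therefore $\theta_x\le\theta_{x-1}$.

Now fix $L>0$. Pairs of consecutive batches that arrive at $x$ more than $L$ apart occur at rate at most $1/L$. Suppose that two consecutive batches of opposite signs arrive within time $L$, and that the clock at $x$ does not ring in between. Then a cancellation occurs at one of the two arrival times. The clock at $x$ is independent of the arrivals, and each cancellation is counted at most twice. Thus
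\[
\theta_{x-1}\le1/L+2e^{\Gamma L}\kappa_x.
\]
Letting $x\to-\infty$ and then $L\to\infty$ shows that $\theta_x\to0$ as $x\to-\infty$. Since $\theta_x\le\theta_{x-1}$, we get $\theta_x=0$ for all $x$.

So almost surely all discrepancies that leave $x$ have the same sign. Their number in $[0,t]$ is then the absolute value of the difference of the two currents, which is $o(t)$ in $L^1$. Hence $D_x=0$. As $\phi$ is strictly increasing, $g=g'$ almost surely, and $\sigma=\mu_\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit} in (R3)]
Mixtures of the $\mu_\lambda$ are stationary, so they belong to $\LL$. Conversely, let $\sigma\in\LL$. By Corollary \ref{cor:commute}, $S^t=Q^tP^t$. Absorbing $Q^{t_i}$ and a shift into the initial distribution, we can write $\sigma=\lim_i\sigma'_i\hP^{t_i}$. For local $f$, the function $\B f$ is also local. So Proposition \ref{prop:keyB} gives $\int\B f\,d\sigma=0$, and Proposition \ref{prop:zrp} completes the proof.
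\end{proof}

\section{Moving frames and proof of Theorem \ref{thm:stat}}\label{sec:frames}
\begin{proof}[Proof of Theorem \ref{thm:stat}]
Let $\sigma\in\II^{k,\ell}$. Since $S$ commutes with shifts, $\sigma=(\sigma\circ\tau_{kt}^{-1})S^{\ell t}$ for every $t$. Hence $\sigma\in\LL$, and Theorem \ref{thm:limit} gives
\[
\sigma=\int_\Lambda\mu_\lambda\,\gamma(d\lambda)+\sum_{n\in\Z}c_n\,\mu_{(n)},
\]
where the sum is present only in (R1) with $q\ne1$.

This representation is unique. Indeed, $c_n=\sigma(\n=n)$, since each $\mu_\lambda$ gives no mass to the configurations on which $\n$ is defined. The measure $\gamma$ is then determined by the law of the asymptotic density, because the mean of $\pi_\lambda$ is strictly increasing in $\lambda$.

One step in the moving frame fixes each $\mu_\lambda$. By \eqref{eq:action}, it maps $\mu_{(n)}$ to $\mu_{(n+J\ell-Ik)}$. So a measure of the above form is stationary if and only if $c_n=c_{n+J\ell-Ik}$ for all $n$. If $J\ell=Ik$, this is no restriction. Otherwise, since $\sum_nc_n\le1$, it forces $c_n=0$ for all $n$. The description of the extreme points follows from the uniqueness of the representation.
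\end{proof}

\end{document}
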